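\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\H{{\mathbb H}}
\def\R{{\mathbb R}}
\def\S{{\mathbb S}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotic stability of harmonic maps from $\H^2$ to $\S^2$]{Asymptotic stability of every co-rotational harmonic map from $\H^2$ to $\S^2$ under the Schr\"odinger map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
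We prove that each finite energy co-rotational harmonic map $Q_\lambda:\H^2\to\S^2$, $0\le\lambda<\infty$, is asymptotically stable under the Schr\"odinger map flow, as conjectured by Lawrie, L\"uhrmann, Oh and Shahshahani. The perturbations have no symmetry and are small in $H^{5/2}$ together with one angular derivative. For large $\lambda$ the linearized operator has two eigenvalues in its spectral gap, and they couple to the continuous spectrum only at orders which tend to infinity with $\lambda$. We prove both Fermi golden rules for every $\lambda$, and we deduce decay by an argument that allows threshold resonances.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the long time behavior of Schr\"odinger maps
\begin{equation}\label{SM}
\partial_tu=u\times\Delta_{\H^2}u,\qquad u:\R\times\H^2\to\S^2\subset\R^3,
\end{equation}
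near stationary solutions. The flow preserves the Dirichlet energy $\frac12\int_{\H^2}|du|^2$, and its stationary solutions are the harmonic maps.

When the domain is $\R^2$, Bejenaru, Ionescu, Kenig and Tataru proved global well-posedness for small energy \cite{BIKT1}, and scattering for equivariant maps of energy below $4\pi$ \cite{BIKT2}. Within their symmetry class, $m$-equivariant harmonic maps are asymptotically stable for $m\ge3$, by work of Gustafson, Kang, Nakanishi and Tsai \cite{GKT,GNT}. For $m=1$ they are unstable \cite{BT}, and nearby solutions can blow up \cite{MRR,Pe}.

On $\H^2$ there is no scaling symmetry. Lawrie, Oh and Shahshahani \cite{LOS1} showed that the finite energy co-rotational (that is, $1$-equivariant) harmonic maps into $\S^2$ form, up to isometries, a family $Q_\lambda$, $0\le\lambda<\infty$, with energies $4\pi\lambda^2/(1+\lambda^2)$. Huang, Wang and Zhao \cite{HWZ} constructed equivariant solutions of \eqref{SM} in the class of $Q_0$, globally in time for small energy, and pointed to the dynamics near $Q_\lambda$ as a problem. Lawrie, L\"uhrmann, Oh and Shahshahani \cite{LLOS} proved that $Q_\lambda$ is asymptotically stable under non-equivariant perturbations, provided that the linearized operator has no eigenvalue below the edge $\frac14$ of its continuous spectrum and no resonance at $\frac14$. This holds for small $\lambda$. Li \cite{Li} treated holomorphic maps into non-positively curved surfaces and small harmonic maps into K\"ahler manifolds.

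For large $\lambda$ this spectral hypothesis is false, because there is an eigenvalue in $(0,\frac14)$ \cite{LOS1,LOS2}. The linearized flow then has solutions which do not decay. It was nevertheless conjectured in \cite[Section 1.1]{LLOS} that every $Q_\lambda$ is asymptotically stable. The proposed mechanism is the radiation damping of Sigal \cite{Si} and Soffer and Weinstein \cite{SW}: a harmonic of the eigenvalue lies in the continuous spectrum and carries energy away. This requires a coupling coefficient to be nonzero, a condition known as the Fermi golden rule. It has been checked at the lowest order in some models \cite{KMM,LPPSS}. In the general theory of higher order resonances \cite{GS,BC,CM,LLY} it is a hypothesis, and \cite{LOS2} notes the lack of a way to verify it for the maps $Q_\lambda$.

Here we prove the conjecture. Regard $\H^2$ as the unit disc $\{z=|z|e^{i\theta}\}$, and let $w=(u_1+iu_2)/(1+u_3)$ be the stereographic coordinate on $\S^2$. Then $Q_\lambda$ is the map $w=\lambda z$. As in \cite{LLOS}, we measure perturbations with one angular derivative:
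\[
\|f\|_{\cH^s}^2=\|f\|_{H^s(\H^2)}^2+\|\partial_\theta f\|_{H^s(\H^2)}^2 .
\]

\begin{theorem}\label{main}
For every $\lambda\in[0,\infty)$ there are $\delta_0,C>0$ and an integer $N\ge1$ with the following property. If $u_0:\H^2\to\S^2$ satisfies $\delta:=\|u_0-Q_\lambda\|_{\cH^{5/2}}\le\delta_0$, then \eqref{SM} has a global solution with $u(0)=u_0$, such that
\[
\sup_{t\in\R}\|u(t)-Q_\lambda\|_{\cH^{5/2}}\le C\delta,\qquad
\int_\R\|u(t)-Q_\lambda\|_{W^{1,\infty}}^{2N}\,dt\le C\delta^2,
\]
and
\[
\lim_{t\to\pm\infty}\|u(t)-Q_\lambda\|_{W^{1,\infty}(\H^2)}=0 .
\]
The solution is unique in the class $u-Q_\lambda\in C_t\cH^{5/2}\cap L^2_{t,\rm loc}\cX$, with $\cX$ as in Section \ref{spaces}.
\end{theorem}

We describe $u$ by $\xi=(w-\lambda z)/(1+\lambda\bar zw)$, which solves an equation $i\partial_t\xi=H\xi+\cN(\xi)$ with $H$ self-adjoint. By an \emph{internal mode} we mean an eigenfunction of $H$ with eigenvalue below $\frac14$, or a resonance function at $\frac14$. We show that there are at most two. They have angular dependence $e^{ik\theta}$ with $k=0$ or $k=1$, and they come from the translations and the dilations of the Euclidean harmonic map. Let $\cK\subset\{0,1\}$ be the set of those which are present, let $\omega_k\in(0,\frac14]$ be their frequencies, and put
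\[
N_k=\min\{n\in\mathbb N:\ n\omega_k>\tfrac14\}.
\]
The $N_k$-th harmonic is the first that can radiate. Its coupling coefficient $\Gamma_k$ is defined in \eqref{Gamma}.

\begin{theorem}\label{FGR}
For every $\lambda$ and every $k\in\cK$ we have $\Gamma_k\ne0$.
\end{theorem}

\begin{theorem}\label{scat}
In the setting of Theorem \ref{main}, suppose that $\frac14$ is not an integer combination of the $\omega_k$, $k\in\cK$. Then there are $\xi_\pm\in\cH^{5/2}$, orthogonal to the eigenfunctions of $H$, such that $\|\xi(t)-e^{-itH}\xi_\pm\|_{\cH^{5/2}}\to0$ as $t\to\pm\infty$.
\end{theorem}

\begin{remark}
In Theorem \ref{main} we take $N=\max_{k\in\cK}N_k$, and $N=1$ if $\cK=\emptyset$. For large $\lambda$ both modes are present, with $N_0\gtrsim\lambda^2$ and $N_1\gtrsim\log\lambda$. Thus Theorem \ref{FGR} involves resonances of unbounded order.
\end{remark}

\begin{remark}
Theorem \ref{main} excludes no value of $\lambda$: there may be a threshold resonance, and harmonics may fall exactly on the threshold. On the other hand, when $\cK=\emptyset$ the theorem of \cite{LLOS} needs smallness only in $\cH^s$ for some $s>1$. We do not reach that regularity.
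\end{remark}

The first difficulty is Theorem \ref{FGR}. The coefficient $\Gamma_k$ is obtained by applying resolvents $N_k-2$ times and pairing with an oscillating generalized eigenfunction. In the variable $\xi$, however, the part of $\cN$ which is holomorphic in $\xi$ is exactly quadratic, so the harmonics obey a quadratic recursion of ordinary differential equations. For $k=0$ the recursion preserves a cone of positive decreasing functions. For $k=1$ and $N_1\ge3$ we show that $\lambda$ is exponentially large in $N_1$, and we compare the recursion with an explicit power series. All numerical inequalities below can be checked by hand.

The second difficulty is to obtain decay without non-resonance conditions, for an equation with derivatives in the nonlinearity. Our expansion plays the role of the refined profile of \cite{CM}, but it is carried out in the time frequency and uses no modulation equations. It only needs the resolvent, as a multiplier in time, to have an integrable kernel, and this remains true across the threshold. The lost derivative is recovered by local smoothing and the radial Sobolev inequality, an idea taken from \cite{LLOS}.

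Section 2 fixes the notation, and Section 3 derives the equation for $\xi$. Section 4 studies $H$. Theorem \ref{FGR} is proved in Section 5, and Theorems \ref{main} and \ref{scat} in Section 6.

\section{Preliminaries}

Implicit constants may depend on $\lambda$.

\subsection{The hyperbolic plane}
Let $r$ be the distance to the origin and $x=|z|^2=\tanh^2(r/2)$. Then $e^{-r}\le1-x\le4e^{-r}$ and
\[
\Delta_{\H^2}=(1-x)^2\partial_z\partial_{\bar z},\qquad {\rm dvol}=\frac{2\,dx\,d\theta}{(1-x)^2}.
\]
A prime denotes $d/dx$. We use throughout
\[
\eps=\lambda^{-2},\qquad F=\frac{\lambda^2x}{1+\lambda^2x},\qquad G=1-F,\qquad \beta=\frac{\lambda}{1+\lambda^2x},
\]
so that $F'=\beta^2=FG/x$. We write $P_k$ for the projection onto functions of the form $f(r)e^{ik\theta}$, and we say that such functions are in sector $k$.

\subsection{Function spaces and basic inequalities}\label{spaces}
Let $\varpi=(\cosh r)^{-1/10}$, and define Hilbert spaces by
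\[
\|f\|_\cX=\|\varpi f\|_{\cH^3},\qquad \|f\|_\cY=\|\varpi^{-1}f\|_{\cH^2},\qquad \|f\|_\cZ=\|\varpi f\|_{\cH^{5/2}} .
\]
We abbreviate $L^q(\R_t;\cX)$ to $L^q\cX$, and similarly for the other spaces.

\begin{lemma}\label{product}
Let $n\ge2$. For each $j\le n$ let $U_j$ be one of $f_j$, $(1-x)\partial_zf_j$, $(1-x)\partial_{\bar z}f_j$ or their conjugates. Let $c$ be smooth on the closed disc, and vanishing on its boundary if $n=2$. Then
\begin{gather*}
\|cU_1\cdots U_n\|_\cY\le C^n\sum_i\|f_i\|_\cX\prod_{j\ne i}\|f_j\|_\cZ,\\
\|cU_1\cdots U_n\|_{H^1}\le C^n\prod_j\|f_j\|_\cZ .
\end{gather*}
\end{lemma}

\begin{proof}
For $r\ge1$, Sobolev embedding on the circle and integration in $r$ give $\sinh r\,|f(r,\theta)|^2\lesssim\|f\|_{\cH^1}^2$. Together with $H^{3/2}\subset L^\infty$, this yields
\[
|U_j|\lesssim e^{-2r/5}\|f_j\|_\cZ,\qquad |\partial_\theta U_j|\lesssim e^{r/10}\|f_j\|_\cZ .
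\]
On each unit ball use the Moser inequality $\|\prod g_j\|_{H^s}\le C^n\sum_i\|g_i\|_{H^s}\prod_{j\ne i}\|g_j\|_{L^\infty}$, $s=1,2$, for the product and for its $\theta$-derivative. At most one factor carries $\partial_\theta$. Hence $c$ and the factors placed in $L^\infty$ contribute $O(e^{-3r/10})=O(\varpi^2)$. Now square and sum over a uniformly locally finite cover.
\end{proof}

\subsection{Fourier transformation}
We put $\widehat f(E)=\int e^{iEt}f(t)\,dt$, so that $D=i\partial_t$ has symbol $E$. The \emph{spectrum} of a function $f$ on $\R\times\H^2$ is the set of $(E,l)\in\R\times\mathbb Z$ with $E\in\operatorname{supp}\widehat{P_{l+1}f}$.

If $\widehat f$ is supported in $|E-E_0|\le\kappa$, then Bernstein's inequality gives $\|(D-E_0)f\|_{L^q}\lesssim\kappa\|f\|_{L^q}$. Consequently, for any integrable operator-valued kernel $K$,
\begin{equation}\label{freeze}
\|K*f-\widehat K(E_0)f\|_{L^q}\lesssim\|f\|_{L^q}\int\|K(s)\|\min(1,\kappa|s|)\,ds .
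\end{equation}
The last integral tends to $0$ with $\kappa$.

\section{The equation in the Coulomb gauge of $Q_\lambda$}

In the coordinate $w$, equation \eqref{SM} reads
\[
iw_t=-(1-x)^2\Big(\partial_z-\frac{2\bar ww_z}{1+|w|^2}\Big)w_{\bar z}.
\]
The function $\xi$ is the stereographic coordinate of $u$ after a rotation which takes $Q_\lambda(z)$ to the north pole. This rotation is smooth on the closed disc, so $\|\xi\|_{\cH^{5/2}}\sim\|u-Q_\lambda\|_{\cH^{5/2}}$ when either side is small. The same then holds for the norms of $W^{1,\infty}$ and $\cX$. Define
\[
D_z=\partial_z-\lambda\beta\bar z,\qquad D_{\bar z}=\partial_{\bar z}+\lambda\beta z,\qquad \psi=D_{\bar z}\xi+\beta\xi^2 .
\]
For $\lambda>0$ we have $D_z=\beta^{-1}\partial_z\beta$ and $D_{\bar z}=\beta\partial_{\bar z}\beta^{-1}$ as operators. Let $J=(1+\lambda^2x)(1-\lambda\bar z\xi)^{-2}$. Differentiating $w=(\xi+\lambda z)/(1-\lambda\bar z\xi)$ gives
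\begin{gather*}
w_t=J\xi_t,\qquad w_z=J(D_z\xi+\beta),\qquad w_{\bar z}=J\psi,\\
\frac{J_z}{J}-\frac{2\bar ww_z}{1+|w|^2}=-\lambda\beta\bar z-\frac{2\bar\xi(D_z\xi+\beta)}{1+|\xi|^2}.
\end{gather*}
Therefore \eqref{SM} is equivalent to
\begin{equation}\label{eq}
i\partial_t\xi=H\xi+\cN(\xi),\qquad
\cN(\xi)=B(\xi,\xi)+\frac{2(1-x)^2\,\bar\xi\,(D_z\xi+\beta)\,\psi}{1+|\xi|^2},
\end{equation}
where
\[
H=-(1-x)^2D_zD_{\bar z},\qquad B(f,g)=-(1-x)^2D_z(\beta fg).
\]
The operator $H$ is the magnetic Laplacian of the Coulomb connection $\nabla_A=d-2iF\,d\theta$ plus a potential. In sector $k$,
\begin{equation}\label{polar}
H=-\partial_r^2-\coth r\,\partial_r+\frac{(k-2F)^2-4FG}{\sinh^2r}.
\end{equation}
It is self-adjoint on $H^2(\H^2)$, and $H+\Delta_{\H^2}$ is a first order operator with coefficients $O(e^{-r})$. That the linearized operator is complex linear was observed in \cite{LLOS}.

Expand $\cN$ into multilinear terms. We record three properties.
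\begin{itemize}
\item[(N1)] Under each term the spectra of the factors add, with a minus sign for conjugated factors. This expresses the invariance of \eqref{eq} under time translations and under $\xi(z)\mapsto e^{-i\alpha}\xi(e^{i\alpha}z)$.
\item[(N2)] Each term has an unconjugated factor, and $B$ is the only term with no conjugated factor.
\item[(N3)] Lemma \ref{product} applies to each term. In particular, for $f,g$ small in $\cZ$ we have $\|\cN(f)\|_{H^1}\lesssim\|f\|_\cZ^2$ and
\[
\|\cN(f+g)-\cN(f)\|_\cY\lesssim(\|f\|_\cZ+\|g\|_\cZ)\|g\|_\cX+\|f\|_\cX\|g\|_\cZ .
\]
\end{itemize}

Finally, the equation for $w$ is the Hamiltonian flow of the $\bar\partial$-energy. Integration by parts shows that solutions $\xi\in C_tH^{5/2}$ conserve
\begin{equation}\label{energy}
\int_{\H^2}\frac{(1-x)^2|w_{\bar z}|^2}{(1+|w|^2)^2}=\int_{\H^2}\frac{(1-x)^2|\psi|^2}{(1+|\xi|^2)^2}
=\langle H\xi,\xi\rangle+O\big(\|\xi\|_{L^\infty}\|\xi\|_{H^1}^2\big).
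\end{equation}

\section{The linearized operator}

\subsection{Internal modes}
For $\xi=z^k\varphi(x)/(1+\lambda^2x)$, the equation $H\xi=E\xi$ becomes
\begin{equation}\label{ode}
x\varphi''+(k+1-2F)\varphi'+\frac{E\varphi}{(1-x)^2}=0 .
\end{equation}
The exponents at $x=1$ are $\frac12\pm\sqrt{1/4-E}$. We call $\varphi$ \emph{regular} if $\xi$ is bounded at the origin. For $E\le\frac14$ we call $\varphi$ \emph{recessive} if $\varphi=O((1-x)^{1/2})$. Each condition selects a line of solutions, and an internal mode is a nonzero solution satisfying both. A \emph{supersolution} is a function which makes the left side of \eqref{ode} non-positive.

We use the following form of Sturm comparison. Let $E\le\frac14$. On an interval $(a,b)$, let $\chi$ be a positive supersolution, and let $\varphi$ be a positive solution which either vanishes at $b<1$, or is recessive with $b=1$. Then
\begin{equation}\label{sturm}
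\varphi/\chi\ \text{ is non-increasing on }(a,b).
\end{equation}
Indeed, the Wronskian $x^{k+1}G^2(\chi\varphi'-\chi'\varphi)$ is non-decreasing. If $b<1$, it is non-positive at $b$. If $b=1$ and it were positive somewhere, then $(\chi/\varphi)'\le-c/(1-x)$ near $1$, which is impossible. If $\chi$ is a strict supersolution, the Wronskian has a negative limit at $a$. For the supersolutions used below, this prevents $\varphi$ from vanishing at $a>0$ and from being regular at $a=0$.

\begin{lemma}\label{modes}
\begin{itemize}
\item[(i)] Let $k\notin\{0,1\}$ and $E\le\frac14$. The regular and the recessive solutions are independent and have no zero in $(0,1)$, and the Green function of $H-E$ in sector $k$ is positive.
\item[(ii)] Let $k\in\{0,1\}$, $x_0=\eps/3$ and $x_1=3\eps$. For $E\le\frac14$, the recessive solution has no zero in $[x_k,1)$. Up to scalars there is at most one internal mode $\Psi_k$ in sector $k$. If it exists, then $x_k<1$, $\omega_k>0$, and $\Psi_k$ has no zero for $0<x<1$.
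\end{itemize}
In particular $\langle Hf,f\rangle\sim\|f\|_{H^1}^2$.
\end{lemma}

\begin{proof}
A positive supersolution for $E=\frac14$ is one for all $E\le\frac14$. For $E=\frac14$ and $\varphi=(1-x)^{1/2}f$, the left side of \eqref{ode} is $(1-x)^{-1/2}$ times
\begin{equation}\label{super}
(1-x)\big(xf''+(k+1-2F)f'\big)-xf'+\Big(F-\frac{2k+1}4\Big)f .
\end{equation}
For $k\ge2$, the choice $f=1$ gives a strict supersolution. For $k\le-1$ we have $(k-2F)^2-4FG\ge k^2$ and $(-\Delta_{\H^2}-\frac14)(1-x)^{1/2}=\frac14(1-x)^{3/2}$. So $\xi=(1-x)^{1/2}e^{ik\theta}$ gives a strict supersolution. This proves (i).

For $k\in\{0,1\}$ we have $F(x_k)=(2k+1)/4$, so $f=1$ works on $(0,x_k)$. Hence the regular solution has no zero in $(0,x_k]$, and it is not recessive if $x_k\ge1$. On $(x_k,1)$ take $f=\int_{x_k}^x(s+\eps)^2s^{-k-1}ds$. The first term of \eqref{super} vanishes. The remainder is negative, because
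\begin{align*}
k=1:&\qquad \tfrac14f\le\tfrac49x<xf',\\
k=0:&\qquad \tfrac34f\le\tfrac34\big(\tfrac12x^2+3.2\,\eps x\big)<(x+\eps)^2=xf' .
\end{align*}
So the recessive solution has no zero in $[x_k,1)$, and an internal mode has no zero at all. Two internal modes with different frequencies would be orthogonal, which is impossible for functions of one sign. Finally $H\ge0$, and $H\xi=0$ with $\xi\in H^2$ forces $\varphi'=0$, hence $\xi=0$.
\end{proof}

The test functions $\varphi=1-x^2$ for $k=0$ and $\varphi=1-x$ for $k=1$ show that both modes exist for large $\lambda$, with $\omega_0\le2\eps(1+\eps)$ and $\omega_1\le(\log(1+\lambda^2)-1)^{-1}$. The eigenvalue $\omega_1$ is the one found in \cite{LOS1}.

\subsection{Smoothing estimates}
Let $R(E)=(E-H)^{-1}$ for $\Im E>0$, and $R(E)=R(E+i0)$ for real $E$. Finer versions of the following estimates, in the absence of internal modes, are in \cite{LLOS2}.

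\begin{lemma}\label{resolvent}
\begin{itemize}
\item[(i)] As an operator $\varpi L^2\to\varpi^{-1}L^2$, and also $\cY\to\cX$, the resolvent extends meromorphically in $\sigma=\sqrt{E-1/4}$ to $\Im\sigma>-\frac1{10}$. Its only poles with $\Im\sigma\ge0$ are at $E=\omega_k$, in sector $k\in\cK$. The range of the polar part is spanned by $\Psi_k$.
\item[(ii)] For $0\le\Im E\le1$ and $|E|$ large, $\|\varpi R(E)\varpi\|_{L^2\to L^2}\lesssim|E|^{-1/2}$ and $\|R(E)\|_{\cY\to\cX}\lesssim1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The free resolvent $R_0:\varpi L^2\to\varpi^{-1}L^2$ is holomorphic in $\Im\sigma>-\frac1{10}$; see \cite{BM}. By elliptic regularity and the decay of the coefficients, $(H+\Delta_{\H^2})R_0$ is compact on $\varpi L^2$. The analytic Fredholm theorem gives the continuation. Elliptic regularity and $[H,\partial_\theta]=0$ give the statement for $\cY\to\cX$.

A pole must appear in some sector. There the kernel of $R$ is the product of the regular solution and the solution asymptotic to $e^{(i\sigma-1/2)r}$, divided by their Wronskian. For real $\sigma\ne0$ the Wronskian is nonzero, since the regular solution is real. For $E\le\frac14$ it vanishes exactly at the internal modes. These zeros are simple: for $E<\frac14$ by self-adjointness, and for $\sigma=0$ because the $\sigma$-derivative of the second solution is a solution asymptotic to $ire^{-r/2}$, which is not recessive.

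(ii) Let $(E-H)f=g$ with $\Im E>0$, and let $X=\tanh(r/10)\partial_r$. Then $\nabla X\gtrsim\varpi^2$ as a quadratic form. Moreover $\Delta\operatorname{div}X$, the magnetic field and the gradient of the potential are $O(\varpi^2)$. Pairing the equation with $Xf+\frac12(\operatorname{div}X)f$ gives
\[
\|\varpi\nabla_Af\|_2^2\lesssim\|\varpi f\|_2^2+\|\varpi^{-1}g\|_2^2+\Im E\,\|f\|_2\|f\|_{H^1}.
\]
Pairing with $f$ bounds the last term by $C|E|^{1/2}\|\varpi f\|_2\|\varpi^{-1}g\|_2$. Pairing with $\varpi^2f$ gives, for large $|E|$,
\[
|E|\,\|\varpi f\|_2^2\lesssim\|\varpi\nabla_Af\|_2^2+\|\varpi^{-1}g\|_2^2 .
\]
Hence $|E|^{1/2}\|\varpi f\|_2+\|\varpi f\|_{H^1}\lesssim\|\varpi^{-1}g\|_2$. Commuting with $H$ and $\partial_\theta$ gives the second bound.
\end{proof}

For $k\in\cK$ fix $\chi_k\in C_c^\infty$ in sector $k$ with $\langle\Psi_k,\chi_k\rangle=1$, and put $\pi_kf=P_kf-\langle f,\chi_k\rangle\Psi_k$. By Lemma \ref{resolvent}(i), $\pi_kR(E)$ has no real pole.

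\begin{proposition}\label{linear}
\begin{itemize}
\item[(i)] Let $P$ be a finite or infinite sum of the $P_j$. Let $\fm$ be a constant plus a $C_c^\infty$ function, vanishing near $\omega_k$ whenever $k\in\cK$ and $PP_k\neq0$. Then $\fm(D)R(D)P:L^2\cY\to L^2\cX$ is bounded. If $\fm\in C_c^\infty$, it is the convolution with an integrable kernel with values in $\mathcal B(\cY,\cX)$. Moreover, for $g\in L^2\cY$ compactly supported in time,
\begin{gather}
\|\fm(D)P\,\mathbf 1_{t>0}e^{-itH}f\|_{L^2\cX}\lesssim\|f\|_{\cH^{5/2}},\label{hom}\\
\Big\|\fm(H)P\int e^{itH}g(t)\,dt\Big\|_{\cH^{5/2}}\lesssim\|\fm(D)Pg\|_{L^2\cY}.\label{dual}
\end{gather}
\item[(ii)] For $k\in\cK$, any $\fm\in C_c^\infty$ and $2\le q\le\infty$,
\[
\big\|\varpi\pi_k\fm(D)\big(R(D)g+\mathbf 1_{t>0}e^{-itH}f\big)\big\|_{L^qL^2}\lesssim\|g\|_{L^q\cY}+\|f\|_{L^2}.
\]
\item[(iii)] On the time interval $[0,1]$,
\[
\|f\|_{C_t\cH^{5/2}\cap L^2\cX}\lesssim\|f(0)\|_{\cH^{5/2}}+\|(i\partial_t-H)f\|_{L^2\cY}.
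\]
\end{itemize}
\end{proposition}

\begin{proof}
The $L^2$ bound in (i) follows from Plancherel's theorem and Lemma \ref{resolvent}. If $\fm\in C_c^\infty$, the symbol has the form $A_1(E)+(E-\frac14+i0)^{1/2}A_2(E)$ with $A_1,A_2\in C_c^\infty$. So the kernel is $O(\langle t\rangle^{-3/2})$.

We recall Kato's theorem \cite[Theorems XIII.25 and XIII.30]{RS}. If $A$ is bounded and $\|AR(E)A^*\|\le M$ for $\Re E$ in an interval $I$ and $0<\Im E\le1$, then $\|Ae^{-itH}\mathbf 1_I(H)f\|_{L^2L^2}\lesssim M^{1/2}\|f\|_2$. Let $O$ be a neighborhood of $\operatorname{supp}\fm$ at positive distance from the poles of $RP$. Apply the theorem with $A=\varpi P$ on dyadic pieces of $O$, whose contributions are orthogonal in $L^2_t$. Since the time Fourier transform of a free solution solves $(H-E)\widehat f=0$, elliptic regularity gives
\[
\|\varpi H^{1/4}e^{-itH}\mathbf 1_O(H)Pf\|_{L^2L^2}\lesssim\|f\|_2,\qquad
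\|e^{-itH}\mathbf 1_O(H)Pf\|_{L^2\cX}\lesssim\|f\|_{\cH^{5/2}} .
\]
The second bound gives \eqref{hom} for $\mathbf 1_O(H)f$. For the remaining part of $f$, the spectral theorem gives $\|\fm(E)R(E)\mathbf 1_{O^c}(H)f\|_{\cH^3}\lesssim\langle E\rangle^{-1}\|f\|_{\cH^{5/2}}$. For \eqref{dual}, write $\fm(H)\int e^{itH}g=\mathbf 1_O(H)\int e^{itH}\fm(D)g$, commute with $H$ and $\partial_\theta$, and use the dual of the first bound.

Part (ii) follows in the same way with $A=\varpi\pi_k$, using Bernstein's inequality for $q>2$. In (iii), the inhomogeneous $L^2\cX$ bound follows from Lemma \ref{resolvent} on the line $\Im E=1$. The other bounds follow from the above at high energy, and are trivial at bounded energy.
\end{proof}

\section{The Fermi golden rule}

Fix $k\in\cK$. In this section we write $\omega=\omega_k$ and $N=N_k\ge2$, so that
\begin{equation}\label{range}
(N-1)\omega\le\tfrac14<N\omega .
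\end{equation}
Define the harmonics of the internal mode by
\begin{equation}\label{harm}
\Phi_1=\Psi_k,\qquad \Phi_n=R(n\omega)\sum_{j=1}^{n-1}B(\Phi_j,\Phi_{n-j}),\quad 2\le n<N .
\end{equation}
The function $\Phi_n$ is in sector $1+n(k-1)$, where $R$ has no pole at $n\omega$ for $n\ge2$. It is regular and recessive. Let $\mathbf e$ be a nonzero regular solution of $H\mathbf e=N\omega\,\mathbf e$ in sector $1+N(k-1)$, and set
\begin{equation}\label{Gamma}
\Gamma_k=\Big\langle\sum_{j=1}^{N-1}B(\Phi_j,\Phi_{N-j}),\ \mathbf e\Big\rangle .
\end{equation}
Whether $\Gamma_k$ vanishes does not depend on the normalization of $\Psi_k$ and $\mathbf e$. Below, a dot denotes the derivative in $\tau=-\log(1-x)$.

\subsection{The translation mode}

\begin{proposition}\label{trans}
If $0\in\cK$, then $\Gamma_0\ne0$.
\end{proposition}

\begin{proof}
Write $\Phi_n=-\beta^{-1}\bar z^{\,n-1}g_n(x)$ with $g_1>0$. Put $S_n=\sum_{j=1}^{n-1}g_jg_{n-j}$ and $\mu_n=x^{n-1}(x+\eps)^2$. Then \eqref{harm} becomes
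\begin{equation}\label{grec}
(x\mu_ng_n')'+\mu_n\Big(2F'+\frac{n\omega}{(1-x)^2}\Big)g_n=\mu_nS_n' ,\qquad 1\le n<N.
\end{equation}
Let $E=N\omega$ and $S=S_N$. Let $e$ be the regular solution of \eqref{ode} in sector $1-N$, positive near $0$; it satisfies $e\sim x^{N-1}$ there. Then $\Gamma_0$ is a nonzero multiple of $\int_0^\infty(-\dot S)e\,d\tau$.

\emph{Step 1: the source decreases.} We claim that $g_n>0>g_n'$ on $(0,1)$ for all $n<N$. If $n\ge2$ and this holds for smaller indices, then $S_n'<0$, so $g_n>0$ by Lemma \ref{modes}(i). For any $n$, once $g_n>0$ and $S_n'\le0$, integration of \eqref{grec} gives first $g_n'<0$ and then
\[
-x\mu_ng_n'(x)\ge n\omega\,g_n(x)\int_0^x\frac{\mu_n(s)}{(1-s)^2}\,ds .
\]
Let $\mu=\mu_{N-1}$. Since $\mu_n(s)/\mu_n(x)\ge\mu(s)/\mu(x)$ for $s\le x$, we get
\begin{equation}\label{Sdec}
-\dot S\ge\frac Ex\,\vartheta S>0,\qquad \vartheta:=\frac{1-x}{\mu}\int_0^x\frac{\mu(s)}{(1-s)^2}\,ds .
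\end{equation}
Let $b=\dot\mu/\mu=(N-2+2F)(1-x)/x$, which is a decreasing function. Then
\begin{equation}\label{etau}
\ddot e+(1-b)\dot e+\frac Exe=0,\qquad \dot\vartheta=1-(1+b)\vartheta .
\end{equation}
We have $\dot\vartheta>0$ near $0$, and $\ddot\vartheta+(1+b)\dot\vartheta=-\dot b\vartheta\ge0$. So $\dot\vartheta>0$ everywhere.

\emph{Step 2: the first zero of $e$ is far out.} Let $\tau_1$ be this zero, and normalize $\dot e(\tau_1)=-1$. After conjugation by $\sqrt{\sinh r}$, the operator \eqref{polar} in sector $1-N$ is $-\partial_r^2$ plus a potential which is at least $\frac14$. By Sturm comparison and \eqref{range}, the first zero has
\[
r\ge\pi(E-\tfrac14)^{-1/2}\ge2\pi\sqrt{N-1}.
\]
There $y:=N(1-x)\le4Ne^{-2\pi\sqrt{N-1}}\le8e^{-2\pi}<0.015$. Hence $b<0.016$ for $\tau\ge\tau_1$. Using $\mu(s)/\mu(x)\ge s^N\ge1-N(1-s)$ for $1-\frac1N\le s\le x$, we also get
\[
\vartheta(\tau_1)\ge1-y-y\log(1/y)>0.92 .
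\]

\emph{Step 3: the first lobe dominates.} By \eqref{etau} and two integrations by parts,
\begin{align*}
\int_0^{\tau_1}\frac Ex\vartheta e\,d\tau&=\vartheta(\tau_1)+\int_0^{\tau_1}(1-2\vartheta)\dot e\,d\tau\\
&=\vartheta(\tau_1)+2\int_0^{\tau_1}\dot\vartheta e\,d\tau>0.92 .
\end{align*}
Let $-U$ be the first minimum of $e$ after $\tau_1$, attained at $\tau_2$. On $[\tau_1,\tau_2]$ we have $|\dot e|\le1$, so $\int_{\tau_1}^{\tau_2}|e|\,d\tau\ge U^2/2$. Integrating the first equation of \eqref{etau} over this interval gives $1\ge0.984\,U+U^2/8$. Hence $U<0.915$. The quantity $e^2+x\dot e^2/E$ decreases for $\tau\ge\tau_1$, so $e\ge-U$ everywhere. By \eqref{Sdec},
\[
\int_0^\infty(-\dot S)e\,d\tau\ge S(\tau_1)\,(0.92-0.915)>0 .\qedhere
\]
\end{proof}

\subsection{The dilation mode: the second harmonic}
For the rest of this section $k=1$, so $\eps<\frac13$ by Lemma \ref{modes}. Put
\begin{gather*}
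m=F^2,\qquad d\nu=\frac{m\,dx}{x(1-x)^2},\qquad p(x)=\min\big(1,2\sqrt{1-x}\big),\\
V(x)=\int_0^x\frac{m(s)}s\,ds=-\log G-F=\sum_{j\ge2}\frac{F^j}j .
\end{gather*}
Equation \eqref{ode} now reads $(m\varphi')'+E\varphi\nu'=0$. Write $\Phi_n=\beta z\varphi_n(x)$ with $\varphi_1(0)=1$, and put $S_n=\sum_{j=1}^{n-1}\varphi_j\varphi_{n-j}$. Then \eqref{harm} becomes
\begin{equation}\label{phirec}
\big(m(\varphi_n'+F'S_n)\big)'+n\omega\varphi_n\nu'=0 .
\end{equation}
For $2\le n\le N$, let $e_n$ be the regular solution of \eqref{ode} with $E=n\omega$ and $e_n(0)=1$. Set
\[
M_n(x)=\int_0^xe_n\,d\nu=-\frac{me_n'}{n\omega},\qquad I_n=\int_0^1S_nM_n\,dF .
\]
Limits of integration always refer to the variable $x$. Integration by parts shows that $\Gamma_1$ is a nonzero multiple of $I_N$.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] If $E\le\frac14$ and $\varphi$ is a recessive solution, positive on $[\frac12,1)$, then $\varphi\le\varphi(\frac12)\,p$ on $[\frac34,1)$.
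\item[(ii)] The function $\varphi_1$ is decreasing, $1-x\le\varphi_1\le p$, and
\begin{equation}\label{omega}
\omega\int_0^1\varphi_1^2\,d\nu\ \ge\ \omega\int_0^1\frac{\varphi_1}{1-x}\,dV\ \ge\ \int_0^1m\,dx .
\end{equation}
\item[(iii)] Let $x_*$ be the first critical point of $e_n$. On $(0,x_*]$, $e_n$ is decreasing and $e_n\ge1-nx$. Moreover $e_n(x_*)<0$, and each later extremum has modulus at most $n\omega/x_*$ times that of the preceding one.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $f=1+x$, the expression \eqref{super} equals $(1-3x)(\frac14+G)$. Apply \eqref{sturm} on $(\frac12,1)$ with $\chi=(1+x)\sqrt{1-x}$.

(ii) Since $\varphi_1>0$, the equation gives $\varphi_1'<0$. Then $\varphi_1\le p$ by (i). The function $U=m((1-x)\varphi_1'+\varphi_1)$ vanishes at $0$ and at $1$, and
\[
U'=\varphi_1\Big(m'-\frac{\omega V'}{1-x}\Big)=\frac{m\varphi_1}{x}\Big(2G-\frac\omega{1-x}\Big)
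\]
changes sign once, from positive to negative. So $U>0$, which means that $\varphi_1/(1-x)$ increases. Integrating $U'$ gives $\omega\int\varphi_1(1-x)^{-1}dV=\int\varphi_1\,dm$. Now \eqref{omega} follows from $\varphi_1\ge1-x$.

(iii) Since $n\omega>\omega$, the function $e_n$ has a zero. It also tends to $0$ at $x=1$, so $x_*$ exists. From $M_n(x_*)=0$ we get $e_n(x_*)<0$. The ratio $e_n/\varphi_1$ decreases while $e_n>0$, so $e_n\le\varphi_1$ on $(0,x_*]$. Integrating the equations gives $-e_n'\le-n\varphi_1'$ there, and hence $1-e_n\le n(1-\varphi_1)\le nx$.

For the last claim write the equation as $\ddot e_n+c\,\dot e_n+(n\omega/x)e_n=0$, where $c\ge1$. Between an extremum of modulus $A$ and the next zero we have $|\dot e_n|\le n\omega A/x_*$. From that zero to the next extremum, $|e_n|+|\dot e_n|$ decreases.
\end{proof}

\begin{proposition}\label{two}
If $N=2$, then $I_2>0$.
\end{proposition}

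\begin{proof}
Up to a positive factor, $I_2=\int_0^1g^2(-e_2')\,dx$ with $g=FG\varphi_1$. By Lemma \ref{basic}(iii), $x_*>\frac12>\eps$, so $(0,\eps)$ contributes positively. On this interval $V\le m$, and so $-e_2'\le\frac12(1-x)^{-2}$. Hence $e_2(\eps)\ge\frac34$. Every maximum of $e_2$ after $x_*$ is at most $(2x_*-1)/(2x_*)<\frac12$. Thus $e_2\le e_2(\eps)$ on $(\eps,1)$. Since $g$ decreases to $0$ there,
\[
\int_\eps^1g^2(-e_2')\,dx=\int_\eps^1(-g^2)'\,\big(e_2(\eps)-e_2\big)\,dx\ge0 .\qedhere
\]
\end{proof}

\subsection{The dilation mode: higher harmonics}
Assume now that $N\ge3$, so that $\omega\le\frac18$. Put $L=\log(1+1/\eps)$ and $\ell=V(1)=L-(1+\eps)^{-1}$.

\begin{lemma}\label{large}
$L\ge1/\omega\ge4(N-1)$.
\end{lemma}

\begin{proof}
Let $\chi=(1-x)^{5/6}(1+\frac5{24}\sqrt x)$. Then
\[
x\chi''+\frac{5\chi}{36(1-x)^2}=(1-x)^{-1/6}\Big[\frac5{36}-\frac5{24}\Big(\frac1{4\sqrt x}+\frac{4\sqrt x}9\Big)\Big]\le0 .
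\]
So $\chi$ is concave. Up to its maximum, $\chi\ge1\ge\varphi_1$. Beyond its maximum it is a supersolution of \eqref{ode} with $E=\omega$. By \eqref{sturm}, $\varphi_1\le\chi$ everywhere. In terms of the digamma function and the beta function $\mathrm B$, one evaluates
\[
\int_0^1\Big(\frac\chi{1-x}-1\Big)\frac{dx}x=2\log2+\frac32\log3-\frac{\sqrt3\,\pi}2+\frac5{24}\,\mathrm B\Big(\frac12,\frac56\Big)<0.79 ,
\]
where $\mathrm B(\frac12,\frac56)=2.24\ldots$ Therefore \eqref{omega} gives
\[
\frac1\omega\le\frac{\ell+0.79}{A},\qquad A:=\int_0^1m\,dx=1-2\eps L+\frac\eps{1+\eps}.
\]
Both $\ell$ and $A$ are decreasing functions of $\eps$, and
\[
\begin{array}{ll}
\ell<1.5,\ A>0.32&\text{if }0.1\le\eps<\frac13,\\
\ell<3.7,\ A>0.6&\text{if }0.01\le\eps\le0.1,\\
\ell<6,\ A>0.9&\text{if }\eps\le0.01\text{ and }L<6 .
\end{array}
\]
Each case gives $1/\omega<8$, which is false. So $L\ge6$. Then $2\eps L^2+\eps<0.21$, and hence $\ell+0.79\le L(1-2\eps L)\le LA$.
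\end{proof}

The errors will be measured by
\[
\eta=\eps(L+4),\qquad \upsilon=\eps\big(\tfrac12L^2+1\big).
\]
Both decrease in $L$ for $L\ge8$. In this range $\eta<0.00403$ and $\upsilon<0.0111$. For $L\ge12$ we have $4\eta\le\upsilon<0.00045$.

We regard $F,G,V$ as functions on $(0,\infty)$. From $x\,dF=\eps\,dV$ and $p^2\le(1-x)(1+4x)$ we obtain
\begin{equation}\label{ints}
\int_0^1\frac{xp^2}{1-x}\,dF\le\eta,\qquad \int_0^\infty\min(x,1)\,V\,dF\le\upsilon .
\end{equation}
From the formulas for $V$ we obtain
\begin{equation}\label{moments}
\int_0^\infty G^{j-2}V\,dF=\frac1{j(j-1)^2}\quad(j\ge2),\qquad \int_0^xV\,dF\le\frac{V(x)}3 .
\end{equation}
For $2\le n<N$ split
\[
\varphi_n=h_n-a_n,\qquad h_n(x)=\int_x^1S_n\,dF .
\]
The next lemma says that $a_n$ is nearly constant where $dF$ is concentrated.

\begin{lemma}\label{green}
Let $2\le n\le N$ and suppose that $|S_n|\le\sigma p^2$. Then
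\begin{equation}\label{MV}
|M_n-V|\le\frac{nx}{1-x},\qquad \Big|I_n-\int_0^1S_nV\,dF\Big|\le n\sigma\eta .
\end{equation}
If $n<N$, there are a number $0<c_n\le1.01\,n\omega/(n-1)$ and a function $Y_n$ such that
\begin{equation}\label{aY}
\begin{gathered}
|a_n-I_nY_n|\le\sigma\eta\,p,\\
|Y_n-c_n|\le1.8\,n\omega x,\qquad 0<Y_n\le(c_n+1.8\,n\omega)\,p .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Write $E=n\omega$ and $e=e_n$. By Lemma \ref{basic}(iii), $|e-(1-x)^2|\le nx$ on $(0,x_*]$. This gives the first bound of \eqref{MV} there. Also $x_*>1/n$. If $x_*\le\frac12$, then by Lemma \ref{large}
\[
0=M_n(x_*)\ge V(1/n)-n\ge L-\log n-1-n>0,
\]
a contradiction. So $x_*>\frac12>E$, and therefore $|e|\le|e(x_*)|\le nx-1$ for $x\ge x_*$. Thus $|e-(1-x)^2|\le nx$ on all of $(0,1)$. With \eqref{ints}, this proves \eqref{MV}.

Let $n<N$, so that $E\le\frac14$. At $x_1=3\eps$ we have $e(x_1)\ge1-3n\eps>0.997$. Let $Y$ be a recessive solution of \eqref{ode}, positive on $[x_1,1)$; it exists by Lemma \ref{modes}. The identities
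\begin{align*}
m(Y'\varphi_1-Y\varphi_1')&=(E-\omega)\int_x^1Y\varphi_1\,d\nu,\\
m(e\varphi_1'-e'\varphi_1)&=(E-\omega)\int_0^xe\varphi_1\,d\nu
\end{align*}
show that $Y/\varphi_1$ increases on $[x_1,1)$ and that $e/\varphi_1$ decreases on $(0,x_1]$. They then give
\[
m\Big(\frac{Y'}Y-\frac{e'}e\Big)(x_1)\ge(E-\omega)\int_0^1\varphi_1^2\,d\nu\ge(n-1)(1-2\eps L),
\]
by \eqref{omega}. So we may normalize $m(eY'-e'Y)=E$. Then $c_n:=Y(x_1)$ satisfies the stated bound, because $1-2\eps L>0.994$.

Put $Y_n(x)=Y(\max(x,x_1))$. On $[x_1,1)$ we have $Y\ge c_n(1-x)$. There $mY'$ decreases from a value at most $E/e(x_1)$, and $m\ge\frac9{16}$. Hence $Y'\le1.8E$. Together with Lemma \ref{basic}(i), this proves the bounds on $Y_n$.

By \eqref{phirec}, $a_n$ is the regular recessive solution of $(ma_n')'+Ea_n\nu'=Eh_n\nu'$. Since $\int_0^1eh_n\,d\nu=I_n$, variation of constants gives
\[
a_n(x)=I_nY(x)+\int_x^1K(x,s)h_n(s)\,d\nu(s),\qquad K(x,s)=e(x)Y(s)-Y(x)e(s).
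\]
Let $x_1\le x\le s$. Then $K\ge0$, because $e/Y$ decreases. Hence $m\,\partial_sK\le E$, and $K\le\frac49(s-x)$. Also
\[
|h_n(s)|\le\sigma p(s)^2(1-s)G(s)\le\sigma p(s)^2(1-s)\,\eps/s .
\]
So the last integral is bounded by $\frac49\sigma\eps\int_x^1p^2(1-s)^{-1}dV\le\frac49\sigma\eta\,p(x)$. This proves \eqref{aY} for $x\ge x_1$, and shows that $|a_n(x_1)|\le\sigma/5$.

On $(0,x_1]$ we have $ma_n'=E\int_0^x(h_n-a_n)\,d\nu$, with $|h_n|\le\sigma$ and $\int_0^xd\nu\le1.2\,m$. So $a_n$ varies there by at most $2\eps\sigma\le\sigma\eta/6$. This completes the proof.
\end{proof}

\begin{proposition}\label{three}
If $N=3$, then $I_3>0$.
\end{proposition}

\begin{proof}
Lemma \ref{green} with $n=2$ and $\sigma=1$ gives $|I_2|\le\frac12+2\eta$, and then
\[
|a_2|\le0.133+0.23\,x,\qquad |a_2|\le0.37\,p .
\]
Since $0\le h_2\le Gp^2$, we have $|\varphi_1\varphi_2|\le(G+0.37)p^2$. Using $G\,dV=F\,dF$ and $xG\le\eps$, we find $\int_0^1Gxp^2(1-x)^{-1}dF\le\eps(\frac12+4\eps\ell)\le\eta/20$. So by \eqref{MV} and \eqref{ints},
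\[
\tfrac12I_3\ge\int_0^1\varphi_1h_2V\,dF-\int_0^1|a_2|V\,dF-1.26\,\eta .
\]
From $\varphi_1\ge1-x$ we get $h_2\ge G-\eps-2\eps\ell$, and then $\varphi_1h_2\ge G-2\eta$ on $(0,1)$. For $x>1$ we have $G-2\eta<0$. Therefore \eqref{ints} and \eqref{moments} give
\[
\tfrac12I_3\ge\Big(\frac1{12}-\eta\Big)-\Big(\frac{0.133}2+0.23\,\upsilon\Big)-1.26\,\eta>0.004 .\qedhere
\]
\end{proof}

For $N\ge4$ we compare with the recursion in which each $a_n$ is a constant $\alpha_n$ and $x$ ranges over $(0,\infty)$. It is solved by formal power series in a variable $X$. Put $Z=X-\sum_{n\ge2}\alpha_nX^n$ and
\[
\sum_{n\ge1}\varphi_n^\circ X^n=\frac Z{1-GZ},\qquad S_n^\circ=\sum_{j=1}^{n-1}\varphi^\circ_j\varphi^\circ_{n-j},\qquad \gamma_n=\int_0^\infty S_n^\circ V\,dF .
\]
Differentiating in $G$ shows that $\varphi_1^\circ=1$ and $\varphi_n^\circ=\int_x^\infty S_n^\circ\,dF-\alpha_n$. By \eqref{moments},
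\begin{equation}\label{gen}
\sum_{n\ge2}\gamma_nX^n=\sum_{j\ge2}\frac{Z^j}{j(j-1)}=Z+(1-Z)\log(1-Z).
\end{equation}
Note that $S_n^\circ$ and $\gamma_n$ depend only on $\alpha_2,\dots,\alpha_{n-1}$.

\begin{lemma}\label{model}
Suppose that $0\le\alpha_j\le c/(j-1)^2$ for $2\le j<n$, where $0\le(n-1)c\le0.3$. Then
\[
1-3(n-1)c\le n(n-1)\gamma_n\le1 .
\]
\end{lemma}

\begin{proof}
Write $-\log(1-Z)=\sum_jl_jX^j/j$. Then $l_1=1$ and
\[
l_j=l_{j-1}-\sum_{i=2}^{j-1}\alpha_il_{j-i}-j\alpha_j .
\]
By induction, $1\ge l_j\ge1-j\sum_{i=2}^j\alpha_i>0$ for $j\le q:=n-1$. Differentiating \eqref{gen} gives
\[
n(n-1)\gamma_n=l_q-q\sum_{j=2}^q\frac{j\alpha_jl_{n-j}}{n-j}.
\]
This is at most $1$ and at least $1-qc\,s_q$, where
\[
s_q=\sum_{i=1}^{q-1}\frac{q+1}{i^2(q-i)}=\frac{q+1}q\Big(\sum_{i<q}\frac1{i^2}+\frac2q\sum_{i<q}\frac1i\Big).
\]
We have $s_1=0$, $s_2=s_3=3$ and $s_4<3$. For $q\ge5$ we have $s_q\le\frac65(\frac{\pi^2}6+\frac56)<3$.
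\end{proof}

\begin{proposition}\label{four}
If $N\ge4$, then $I_N>0$.
\end{proposition}

\begin{proof}
Here $\omega\le\frac1{12}$ and $L\ge12$. Extend $\varphi_n$, $a_n$ and $S_n$ by zero for $x>1$. Put $\|f\|=\int_0^\infty|f|V\,dF$, and choose $\alpha_n=c_nI_n$. We have $|\varphi_1|\le p$ and $\|\varphi_1-\varphi_1^\circ\|\le\upsilon$. We prove by induction that for $2\le j<N$
\begin{equation}\label{ind}
0\le\alpha_j\le\frac{1.05\,\omega}{(j-1)^2},\qquad |\varphi_j|\le(1+G)^{j-1}p,\qquad \|\varphi_j-\varphi_j^\circ\|\le3^{j-2}\upsilon .
\end{equation}

Let $2\le n\le N$, and assume \eqref{ind} for $2\le j<n$. Then $|S_n|\le(n-1)(1+G)^{n-2}p^2\le\sigma p^2$ with $\sigma=(n-1)2^{n-2}$. Majorizing $Z$ by $X/(1-X)$ gives $|\varphi_j^\circ|\le(1+G)^{j-1}$ for $j<n$. Hence
\[
\|S_n-S_n^\circ\|\le\sum_{j=1}^{n-1}2^{n-j}\|\varphi_j-\varphi_j^\circ\|\le2\cdot3^{n-2}\upsilon .
\]
Moreover $n\sigma\eta\le n(n-1)2^{n-4}\upsilon\le1.5\cdot3^{n-2}\upsilon$. So \eqref{MV} yields
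\[
n(n-1)|I_n-\gamma_n|\le3.5\,n(n-1)3^{n-2}\upsilon\le
\begin{cases}0.03,&n<N,\\0.18,&n=N.\end{cases}
\]
For the last step we used $L\ge4(N-1)$. The worst case is $N=4$, $L=12$, since increasing $L$ by $4$ divides $\upsilon$ by more than $30$. Lemma \ref{model} with $c=1.05\,\omega$, together with \eqref{range}, gives $0.21\le n(n-1)\gamma_n\le1$. For $n=N$ this proves $I_N>0$.

For $n<N$ it gives $0<n(n-1)I_n\le1.03$, and the bound on $\alpha_n$ follows. By \eqref{aY}, $|a_n|\le(0.25+\sigma\eta)p\le p$. Also $|h_n|\le((1+G)^{n-1}-1)p^2$. This proves the second bound in \eqref{ind}. Finally,
\[
\varphi_n-\varphi_n^\circ=\int_x^\infty(S_n-S_n^\circ)\,dF-(a_n-\alpha_n).
\]
By Fubini's theorem and \eqref{moments}, the first term has norm at most $\frac13\|S_n-S_n^\circ\|\le2\cdot3^{n-3}\upsilon$. By \eqref{aY} and \eqref{ints}, the second has norm at most
\[
1.8\,n\omega I_n\upsilon+\tfrac12\sigma\eta\le(0.2+\sigma/8)\,\upsilon\le3^{n-3}\upsilon .
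\]
This closes the induction.
\end{proof}

Propositions \ref{trans}, \ref{two}, \ref{three} and \ref{four} together prove Theorem \ref{FGR}.

\section{The Cauchy problem}

From now on $N=\max_{k\in\cK}N_k$, with $N=1$ if $\cK=\emptyset$. By Proposition \ref{linear}(iii), (N3) and the contraction principle, small data $\xi_0\in\cH^{5/2}$ generate a unique solution of \eqref{eq} on $[0,1]$ in $C_t\cH^{5/2}\cap L^2\cX$, with norm $O(\|\xi_0\|_{\cH^{5/2}})$. So a solution can be continued as long as it stays small in $\cH^{5/2}$.

\subsection{Radiation damping}

\begin{proposition}\label{apriori}
Let $\xi$ be such a solution on $[0,T]$, with $\sup_{[0,T]}\|\xi\|_{\cH^{5/2}}\le\delta$. Put $v=\mathbf 1_{[0,T]}\xi$. If $\delta$ is small enough depending only on $\lambda$, then, uniformly in $T$,
\begin{gather}
\|\xi(T)\|_{\cH^{5/2}}\lesssim\|\xi_0\|_{\cH^{5/2}}+\delta^2,\label{ap1}\\
\|v\|_{L^{2N}\cZ}^{2N}+\sum_{j\ge0}\|v\|_{L^2([j,j+1];\cX)}^{2N}\lesssim\delta^2 .\label{ap2}
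\end{gather}
\end{proposition}

\begin{proof}
We use a small parameter $\kappa$, to be fixed in terms of $\lambda$ before $\delta$ is chosen. In this proof, implicit constants may depend on $\kappa$. The symbol $o(1)$ denotes a quantity which depends only on $\lambda$ and $\kappa$, and tends to $0$ with $\kappa$.

On all of $\R$ we have
\begin{equation}\label{veq}
(D-H)v=\cN(v)+i\xi_0\,\delta_{t=0}-i\xi(T)\,\delta_{t=T},
\end{equation}
and $v$ is the solution which vanishes for $t<0$. Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For $k\in\cK$ define
\[
\Pi_k=\chi\Big(\frac{D-\omega_k}\kappa\Big)P_k,\qquad \zeta_k=\Pi_kv,
\]
and put
\[
a=\sum_{k\in\cK}\|\zeta_k\|_{L^{2N}\cX},\qquad K=\Big(1-\sum_{k\in\cK}\Pi_k\Big)R(D).
\]
The spectrum of $\zeta_k$ lies within distance $\kappa$ of $\mathbf s_k=(\omega_k,k-1)$. The vectors $\mathbf s_k$, $k\in\cK$, are linearly independent.

Apply $\Pi_k$ to \eqref{veq}. Then (N3) and elliptic regularity give $\|\zeta_k\|_{L^\infty\cX}\lesssim\delta$. By Duhamel's formula and Proposition \ref{linear}(i),
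\begin{equation}\label{LS}
v=\sum_{k\in\cK}\zeta_k+K\cN(v)+b,\qquad \|b\|_{L^2\cX}\lesssim\delta,
\end{equation}
where $b$ comes from the two Dirac masses. The number $a$ depends continuously on $T$ and vanishes for $T=0$. So we may assume $a\le1$, provided that we deduce $a\lesssim\delta^{1/N}$.

\emph{Step 1: expansion.} Let $v_1=\sum_k\zeta_k$. For $2\le n\le N$, let $\cN_n$ be the part of degree $n$ of $\cN(v_1+\dots+v_{n-1})$, where $v_j$ is given degree $j$, and let $v_n=K\cN_n$. By (N1), the spectra of $\cN_n$ and $v_n$ lie within distance $n\kappa$ of the sums of $n$ vectors $\pm\mathbf s_k$. On such functions $K$ acts by convolution with an integrable kernel. Lemma \ref{product} and H\"older's inequality then give
\begin{equation}\label{vn}
\|v_n\|_{L^\infty\cX}+\|\cN_n\|_{L^\infty\cY}\lesssim\delta^n,\qquad
\|v_n\|_{L^{2N/n}\cX}+\|\cN_n\|_{L^{2N/n}\cY}\lesssim a^n .
\end{equation}
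Put
\[
\rho=v-\sum_{n=1}^Nv_n,\qquad \mathcal E=\cN(v)-\sum_{n=2}^N\cN_n .
\]
Then $\rho\in L^2\cX$ and $\|\rho\|_{L^\infty\cZ}\lesssim\delta$. By \eqref{LS}, $\rho=K\mathcal E+b$. The difference $\cN(\sum v_n)-\sum\cN_n$ consists of terms of degree at least $N+1$, so it is $O(\delta a^N)$ in $L^2\cY$. By (N3), $\|\mathcal E\|_{L^2\cY}\lesssim\delta\|\rho\|_{L^2\cX}+\delta a^N$. For small $\delta$ we conclude that
\begin{equation}\label{rem}
\|\rho\|_{L^2\cX}\lesssim\delta,\qquad \|\mathcal E\|_{L^2\cY}\lesssim\delta^2+\delta a^N .
\end{equation}

\emph{Step 2: $\zeta_k$ is nearly a multiple of $\Psi_k$.} Let $A_k(t)=\langle\zeta_k(t),\chi_k\rangle$, so that $\pi_k\zeta_k=\zeta_k-A_k\Psi_k$. By \eqref{vn}, \eqref{rem} and Bernstein's inequality, any smooth localization of $\cN(v)$ to bounded time frequencies is $O(\delta)$ in $L^{2N}\cY$. So Proposition \ref{linear}(ii) gives $\|\varpi\pi_k\zeta_k\|_{L^{2N}L^2}\lesssim\delta$. By \eqref{veq},
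\[
(H-\omega_k)\pi_k\zeta_k=(H-\omega_k)\zeta_k=(D-\omega_k)\zeta_k+O(\delta)\quad\text{in }L^{2N}(\varpi^{-1}H^1).
\]
Elliptic regularity and Bernstein's inequality now yield
\begin{equation}\label{align}
\|\zeta_k-A_k\Psi_k\|_{L^{2N}\cX}\le o(1)\,a+O(\delta).
\end{equation}

\emph{Step 3: the radiation is bounded.} Fix a sector $j$ and $\fm\in C_c^\infty(\frac14,\infty)$. Let $\mathbf e_E$ be the regular solution of $H\mathbf e_E=E\mathbf e_E$ in this sector, normalized at the origin. The map $E\mapsto\varpi\mathbf e_E\in L^2$ is smooth on $(\frac14,\infty)$. So the formula
\[
\widehat{\cT g}(E)=\fm(E)\,\langle\widehat g(E),\mathbf e_E\rangle
\]
defines the convolution with a Schwartz kernel with values in $\cY^*$. In the eigenfunction expansion of \eqref{polar}, the spectral density is continuous and positive on $(\frac14,\infty)$. Hence, for $g\in L^2\cY$ compactly supported in time,
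\begin{equation}\label{iso}
\|\cT g\|_{L^2(\R)}\sim\Big\|\fm(H)P_j\int e^{itH}g(t)\,dt\Big\|_{L^2}.
\end{equation}
For $g=\cN(v)$ the integral equals $i(e^{iTH}\xi(T)-\xi_0)$. With Bernstein's inequality we get
\begin{equation}\label{rad}
\|\cT\cN(v)\|_{L^q(\R)}\lesssim\delta,\qquad 2\le q\le\infty .
\end{equation}

\emph{Step 4: the radiation controls the internal modes.} Fix $k\in\cK$, and let $n=N_k$ and $q=2N/n\ge2$. In Step 3 take the sector $1+n(k-1)$, and choose $\fm$ independent of $\kappa$ with $\fm(n\omega_k)=1$. If $\operatorname{supp}\fm$ and $\kappa$ are small, then $\cT$ annihilates all terms of $\cN_2,\dots,\cN_N$, except those whose vectors $\pm\mathbf s_0,\pm\mathbf s_1$ add up to exactly $n\mathbf s_k$.

By linear independence, $\cT\cN_j=0$ for $j<n$. In $\cN_n$, only terms in which all $n$ vectors equal $+\mathbf s_k$ survive. By (N2), a term which involves a conjugation at any stage has at least one vector with a minus sign. Thus $\cT\cN_n=\cT\sum_jB(w_j,w_{n-j})$, where
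\[
w_1=\zeta_k,\qquad w_j=K\sum_{i=1}^{j-1}B(w_i,w_{j-i}),\quad 2\le j<n .
\]
By \eqref{vn} and \eqref{rem}, the terms $\cT\cN_j$ with $j>n$ and the term $\cT\mathcal E$ are $O(\delta)$ in $L^q$. So \eqref{rad} gives
\begin{equation}\label{chiral}
\Big\|\cT\sum_{j=1}^{n-1}B(w_j,w_{n-j})\Big\|_{L^q}\lesssim\delta .
\end{equation}

The spectrum of $w_j$ lies within distance $j\kappa$ of $j\mathbf s_k$. For $j\ge2$ this point differs from $\mathbf s_0$ and $\mathbf s_1$. So for small $\kappa$, the operator $K$ in the definition of $w_j$ is the convolution with an integrable kernel which is independent of $\kappa$, and whose symbol at $j\omega_k$ is $R(j\omega_k)$. This is also true if $j\omega_k=\frac14$. By \eqref{freeze}, \eqref{align}, \eqref{harm} and induction,
\[
\|w_j-A_k^j\Phi_j\|_{L^{2N/j}\cX}\le o(1)\,a^j+O(\delta),\qquad 1\le j<n .
\]
Apply \eqref{freeze} once more, now to $\cT$. Then \eqref{chiral} becomes
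\[
|\Gamma_k|\,\|A_k\|_{L^{2N}}^n\le o(1)\,a^n+O(\delta).
\]
By Theorem \ref{FGR}, $\Gamma_k\ne0$. Taking $n$-th roots, summing over $k$ and using \eqref{align}, we obtain $a\le o(1)\,a+O(\delta^{1/N})$. Fix $\kappa$ so small that this $o(1)$ is at most $\frac12$. Then
\begin{equation}\label{final}
a\lesssim\delta^{1/N},\qquad \|\mathcal E\|_{L^2\cY}\lesssim\delta^2 .
\end{equation}
Together with \eqref{vn} and \eqref{rem}, this proves \eqref{ap2}.

\emph{Step 5: the Sobolev norm.} Let $P=\sum_{|j|\le N+1}P_j$, and let $\fm_0\in C_c^\infty$ equal $1$ on $[-N,N]$. The operators $1-P$ and $1-\fm_0(D)$ annihilate every $\cN_n$. So Duhamel's formula, \eqref{dual} and \eqref{final} give
\[
\|(1-\fm_0(H)P)\xi(T)\|_{\cH^{5/2}}\lesssim\|\xi_0\|_{\cH^{5/2}}+\delta^2 .
\]
By the conservation of \eqref{energy} and Lemma \ref{modes},
\[
\|\fm_0(H)P\xi(T)\|_{\cH^{5/2}}\lesssim\|\xi(T)\|_{L^2}\lesssim\|\xi_0\|_{H^1}.
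\]
This proves \eqref{ap1}.
\end{proof}

\subsection{Global existence and asymptotics}
The symmetry $\xi(t,z)\mapsto\overline{\xi(-t,\bar z)}$ allows us to consider only $t\ge0$.

\begin{proof}[Proof of Theorem \ref{main}]
The local theory, \eqref{ap1} and a continuity argument give a global solution with $\sup_t\|\xi(t)\|_{\cH^{5/2}}\lesssim\|\xi_0\|_{\cH^{5/2}}$. Let $T\to\infty$ in \eqref{ap2}. Since $\cZ\subset W^{1,\infty}$, we obtain the integral bound. We also obtain
\begin{equation}\label{locdecay}
\|\xi\|_{L^2([t,t+1];\cX)}\to0\qquad\text{as }t\to\infty .
\end{equation}
By \eqref{eq}, $\partial_t\xi$ is bounded in $L^2$, so \eqref{locdecay} implies $\|\varpi\xi(t)\|_{L^2}\to0$. Interpolation with the $H^{5/2}$ bound shows that $\xi(t)\to0$ in $C^1$ on compact sets. Finally, $|\xi|+|\nabla\xi|\lesssim e^{-2r/5}$ uniformly in time, by the proof of Lemma \ref{product}. Hence $\|\xi(t)\|_{W^{1,\infty}}\to0$.
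\end{proof}

\begin{proof}[Proof of Theorem \ref{scat}]
Let $g_T=\mathbf 1_{[0,T]}\cN(\xi)$. Suppose that $S$ is a time-independent bounded operator plus the convolution with a Schwartz kernel. By (N3) and \eqref{locdecay}, $Sg_T-\mathbf 1_{t<T}Sg_\infty\to0$ in $L^2_t$ as $T\to\infty$. So if $Sg_T$ is bounded in $L^2_t$, then it converges in $L^2_t$.

By \eqref{rad}, this applies to every operator $\cT$ of Step 3. By \eqref{final}, it applies to $1-P$ and to $1-\fm_0(D)$. By hypothesis, we can choose $\kappa$ so that the time frequencies of all $v_n$ and $\cN_n$ avoid a neighborhood of $\frac14$. Then it also applies to $\fm(D)$, for $\fm$ supported in that neighborhood.

Now use \eqref{iso}, \eqref{dual} and a partition of unity on $[\frac14,\infty)$. They show that the part of $e^{iTH}\xi(T)=\xi_0-i\int e^{itH}g_T\,dt$ in the continuous subspace of $H$ is Cauchy in $\cH^{5/2}$. The components along the eigenfunctions tend to zero, because $\xi(t)\rightharpoonup0$ in $L^2$.
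\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} D. Bambusi and S. Cuccagna, \emph{On dispersion of small energy solutions to the nonlinear Klein Gordon equation with a potential}, Amer. J. Math. 133 (2011).

\bibitem{BIKT1} I. Bejenaru, A. Ionescu, C. Kenig and D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. 173 (2011).

\bibitem{BIKT2} I. Bejenaru, A. Ionescu, C. Kenig and D. Tataru, \emph{Equivariant Schr\"odinger maps in two spatial dimensions}, Duke Math. J. 162 (2013).

\bibitem{BT} I. Bejenaru and D. Tataru, \emph{Near soliton evolution for equivariant Schr\"odinger maps in two spatial dimensions}, Mem. Amer. Math. Soc. 228 (2014).

\bibitem{BM} D. Borthwick and J. Marzuola, \emph{Dispersive estimates for scalar and matrix Schr\"odinger operators on $\H^{n+1}$}, arXiv:1410.8829.

\bibitem{CM} S. Cuccagna and M. Maeda, \emph{Revisiting asymptotic stability of solitons of nonlinear Schr\"odinger equations via refined profile method}, arXiv:2111.02681.

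\bibitem{GS} Z. Gang and I. M. Sigal, \emph{Relaxation of solitons in nonlinear Schr\"odinger equations with potential}, arXiv:math-ph/0603060.

\bibitem{GKT} S. Gustafson, K. Kang and T.-P. Tsai, \emph{Asymptotic stability of harmonic maps under the Schr\"odinger flow}, Duke Math. J. 145 (2008).

\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010).

\bibitem{HWZ} J. Huang, Y. Wang and L. Zhao, \emph{Equivariant Schr\"odinger maps from two dimensional hyperbolic space}, arXiv:1705.00260.

\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc. 30 (2017).

\bibitem{LLOS} A. Lawrie, J. L\"uhrmann, S.-J. Oh and S. Shahshahani, \emph{Asymptotic stability of harmonic maps on the hyperbolic plane under the Schr\"odinger maps evolution}, Comm. Pure Appl. Math. 76 (2023); arXiv:1909.06899.

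\bibitem{LLOS2} A. Lawrie, J. L\"uhrmann, S.-J. Oh and S. Shahshahani, \emph{Local smoothing estimates for Schr\"odinger equations on hyperbolic space}, Mem. Amer. Math. Soc. (2023).

\bibitem{LOS1} A. Lawrie, S.-J. Oh and S. Shahshahani, \emph{Stability of stationary equivariant wave maps from the hyperbolic plane}, Amer. J. Math. 139 (2017).

\bibitem{LOS2} A. Lawrie, S.-J. Oh and S. Shahshahani, \emph{Gap eigenvalues and asymptotic dynamics of geometric wave equations on hyperbolic space}, arXiv:1502.00697.

\bibitem{LLY} Z. Lei, J. Liu and Z. Yang, \emph{Energy transfer and radiation in Hamiltonian nonlinear Klein--Gordon equations: general case}, arXiv:2307.16191.

\bibitem{Li} Z. Li, \emph{On global dynamics of Schr\"odinger map flows on hyperbolic planes near harmonic maps}, arXiv:2008.06707.

\bibitem{LPPSS} J. L\"uhrmann, J. M. Palacios, F. Pusateri, W. Schlag and S. Shahshahani, \emph{Asymptotic stability of the degree-one vortex in the abelian Yang--Mills--Higgs model}, arXiv:2608.10610, and its companion on spectral theory and numerics, arXiv:2608.10608.

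\bibitem{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013).

\bibitem{Pe} G. Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. 330 (2014).

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}, Academic Press, 1978.

\bibitem{Si} I. M. Sigal, \emph{Nonlinear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993).

\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999).

\end{thebibliography}

\end{document}
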